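\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\LL}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\ep}{\varepsilon}

\title{Odd moments of the singular series in short ranges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R_k(h)$ be the sum of the centered singular series over $k$-tuples in $[1,h]$. Kuperberg proved that $R_3(h)\ll h(\log h)^5$, and de la Bret\`eche found the asymptotic $\frac94h(\log h)^2$. We prove a local asymptotic formula for every odd $k\ge3$. We evaluate $R_k(h+J)-R_k(h)$ for all large $h$ when $J$ is as small as $\exp((\log h)^{2/3}\log\log h)$, and for almost all $h$ when $J=1$. Over $\F_q[t]$ we show that the $k$th cumulant of these sums, over an interval of size $N$, is $O(N^{1+\ep})$ once $q$ is large in terms of $k$ and $\ep$.
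\end{abstract}
\maketitle

\section{Introduction}

How do the moments of the primes in a short interval change when the interval is made slightly longer? The Hardy--Littlewood conjectures turn this into a question about the singular series
\[
\Sg(\D)=\prod_p\Big(1-\frac1p\Big)^{-|\D|}\Big(1-\frac{\nu_p(\D)}p\Big),\qquad
\Sg_0(\D)=\sum_{\mathcal J\subseteq\D}(-1)^{|\D\setminus\mathcal J|}\Sg(\mathcal J),
\]
where $\nu_p(\D)$ counts the classes modulo $p$ met by $\D$. The moments are governed by
\[
R_k(h)=\sum_{\substack{1\le d_1,\dots,d_k\le h\\ d_i\text{ distinct}}}\Sg_0(\{d_1,\dots,d_k\}).
\]
Montgomery and Soundararajan \cite{MS} proved that
\begin{equation}\label{eq:MS}
R_k(h)=\mu_k\big(-h\log h+(2-\gamma-\log2\pi)h\big)^{k/2}+O(h^{k/2-1/(7k)+\ep}),
\end{equation}
where $\mu_k$ is the $k$th moment of a standard Gaussian. For odd $k$ the main term vanishes. Kuperberg \cite{K}, following Lemke Oliver and Soundararajan \cite{LOS}, conjectured that $R_k(h)$ then has order $h^{(k-1)/2}(\log h)^{(k+1)/2}$, and she proved $R_3(h)\ll h(\log h)^5$. Bloom and Kuperberg \cite{BK} obtained $R_k(h)\ll h^{(k-1)/2}(\log h)^{O_k(1)}$ for all odd $k$. De la Bret\`eche \cite{dlB} proved
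\begin{equation}\label{eq:dlB}
R_3(h)=\tfrac94h(\log h)^2+O\big(h\log h\,(\log\log h)^{12}\big),
\end{equation}
and conjectured the leading constant for every odd $k$.

In this paper we study the difference quotients
\[
\Delta_JR_k(h)=\frac{R_k(h+J)-R_k(h)}J .
\]
By translation invariance, $\Delta_1R_k(h)$ is $k$ times the sum of $\Sg_0(\{0,d_1,\dots,d_{k-1}\})$ over distinct $d_i\in[1,h]$. Sums with one point held fixed describe the primes that follow a given prime, and they occur in the heuristics of \cite{LOS}. For $k=2$, Friedlander and Goldston \cite{FG} showed that
\begin{equation}\label{eq:FG}
\Delta_1R_2(h)=-\log h+O\big((\log h)^{2/3}\big).
\end{equation}
U\u{g}urdo\u{g}an \cite{U} has treated triples with two fixed points at distance $3\cdot2^n$.

An asymptotic formula for $R_k(h)$ says little about these quotients: even a power saving would reach only those $J$ that exceed a fixed power of $h$. Our main result goes well below that range.

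\begin{theorem}\label{thm:main}
Let $k\ge3$ be odd, and put $c_k=(-1)^{(k-3)/2}\,\frac98(k-1)\binom k3\mu_{k-3}$. With an absolute constant $C$, the formula
\begin{equation}\label{eq:main}
\Delta_JR_k(h)=c_k\,h^{(k-3)/2}(\log h)^{(k+1)/2}\Big(1+O\Big(\frac{(\log\log h)^C}{\log h}\Big)\Big)
\end{equation}
holds
\begin{enumerate}
\item[(a)] for all large $h$ and all integers $J$ with $\exp((\log h)^{2/3}\log\log h)\le J\le h/\log h$;
\item[(b)] for $J=1$ and all but $O(H(\log H)^{-A})$ integers $h\le H$, for any fixed $A>0$.
\end{enumerate}
Moreover, $\Delta_1R_k(h)\ll h^{(k-3)/2}(\log h)^{(k+11)/2}$ for every $h\ge2$. The implied constants depend at most on $k$ and $A$.
\end{theorem}

Summing (a) gives the asymptotic formula for $R_k(h)$ predicted in \cite{dlB}. For $k=3$, part (b) says that
\[
R_3(h+1)-R_3(h)=\tfrac94(\log h)^2+O\big(\log h\,(\log\log h)^C\big)
\]
for almost all $h$. This error term is sharp up to the power of $\log\log h$. Indeed, $\Sg(\{0,h\})$ and $\Sg(\{0,d,h\})$ vanish for odd $h$, so for every odd $h$ we have by \eqref{eq:FG}
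\[
\Delta_1R_3(h)-\Delta_1R_3(h-1)=6\sum_{0<d<h}\Sg_0(\{0,d,h\})=-6\Delta_1R_2(h-1)=(6+o(1))\log h .
\]
We have not been able to remove the exceptional set in (b); see Section \ref{sec:open}.

To pass from $k=3$ to larger $k$ we use the cumulants $K_k$, defined by
\begin{equation}\label{eq:cum}
\sum_{k\ge1}K_k\frac{z^k}{k!}=\log\sum_{k\ge0}R_k\frac{z^k}{k!},\qquad\text{so that}\qquad R_k=\sum_\pi\prod_{S\in\pi}K_{|S|}.
\end{equation}
Here $\pi$ runs over the partitions of $\{1,\dots,k\}$. For example $K_1=0$, $K_2=R_2$, $K_3=R_3$ and $K_5=R_5-10R_2R_3$.

\begin{theorem}\label{thm:cum}
Let $\beta_2=\beta_3=0$, and let $\beta_k=\frac{k-3}2-\frac1{15}$ for $k\ge4$. For all $k\ge2$, $h\ge1$ and $\ep>0$,
\[
K_k(h+1)-K_k(h)\ll_{k,\ep}h^{\beta_k+\ep}.
\]
\end{theorem}

One may hope that every cumulant is as small as the third. We prove this for polynomials over a large fixed finite field. As in \cite{K}, define the singular series by a product over the monic irreducibles of $\F_q[t]$. Let $R_k(q^h)$ be the sum of $\Sg_0$ over $k$-tuples of distinct polynomials of degree less than $h$, and define $K_k(q^h)$ by \eqref{eq:cum}.

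\begin{theorem}\label{thm:ff}
For each $k\ge2$ there is a constant $C_k$, independent of $q$, such that $K_k(q^h)\ll_{k,q}C_k^h\,q^h$ for all $h\ge1$. In particular, if $q\ge C_k^{1/\ep}$ then
\[
K_k(q^h)\ll_{k,q}(q^h)^{1+\ep}.
\]
\end{theorem}

In this setting Kuperberg proved $R_5(q^h)\ll(q^h)^{2+\ep}$ for all $q$. For large $q$, inserting Theorem \ref{thm:ff} into \eqref{eq:cum} identifies the main term, with a saving of a whole power of $q^h$.

\begin{corollary}
Let $k\ge5$ be odd, and let $q$ be large in terms of $k$ and $\ep$. Then
\[
R_k(q^h)=\binom k3\mu_{k-3}R_3(q^h)R_2(q^h)^{(k-3)/2}+O_{k,q}\big((q^h)^{(k-3)/2+\ep}\big).
\]
\end{corollary}

Several ingredients come from earlier work. The parametrization of three denominators by $g,x,y,z$ and the use of the spacing of fractions are in \cite{K}. Ordering $x,y,z$ by size and using the oscillation of $\mu(g)$ to make $g$ small are ideas of \cite{dlB}. Our counts of sums of fractions build on \cite{MV,BK}; solutions without vanishing subsums were studied for unit fractions in \cite{HB,KK}. Vinogradov's method is already the source of the exponent $2/3$ in \eqref{eq:FG}, and it is also used in \cite{U}.

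Section \ref{sec:three} proves Theorem \ref{thm:main} for $k=3$. Section \ref{sec:higher} proves Theorem \ref{thm:cum} and completes Theorem \ref{thm:main}. Section \ref{sec:ff} proves Theorem \ref{thm:ff}, and Section \ref{sec:open} discusses what remains open.

We write $e(\alpha)=e^{2\pi i\alpha}$, $c_m(n)$ for the Ramanujan sum, and $\tau$ for the divisor function. The notation $x\sim X$ means $X\le x<2X$, where $X$ is an integral power of $2$.

\section{Three-term integer sums: Proof of Theorem \ref{thm:main} for $k=3$}\label{sec:three}

In this section $H$ is large, $h\in[H,2H]$ is an integer, $t\in[H,3H]$ is real, and
\[
\LL=\log H,\qquad\ell=\log\LL,\qquad\Lambda=\LL^B,\qquad W=\exp(\LL^{2/3}\ell^{1/2}).
\]
The constant $B$ is large in terms of $A$. The letter $C$ denotes an absolute constant, which may change from line to line but does not depend on $B$. Implied constants may depend on $B$. A function on $[H,3H]$ is \emph{tame} if it has Lipschitz constant $O(\LL\ell^C)$.

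\begin{theorem}\label{thm:three}
The estimates
\[
\Delta_JR_3(h)=\tfrac94\LL^2+O(\LL\ell^C),\qquad\Delta_JR_2(h)=-\LL+O(\ell^C)
\]
hold for all $h$ if $W^{10}\le J\le H$, and for all but $O(H\LL^{-A})$ values of $h$ if $J=1$. For all $h$ we have $\Delta_1R_3(h)\ll\LL^7$ and $\Delta_1R_2(h)\ll\LL$.
\end{theorem}

We first evaluate increments of length at least $H/\Lambda^2$. We then compare shorter increments with these, by bounding the high frequencies in a trigonometric expansion.

\subsection{Preparing for the proof of Theorem \ref{thm:three}}

Let $P=\prod_{p\le H^6}p$ and $\Pi=P/\phi(P)\asymp\LL$, and put
\[
V_j(t)=\frac1P\int_0^P\big(\Pi\cdot\#\{s<n\le s+t:(n,P)=1\}-t\big)^j\,ds .
\]
Restricting the Euler products to $p\mid P$ changes $R_2$ and $R_3$ by $O(1)$. The restricted $\Sg_0(\D)$ is the mean of $\prod_{d\in\D}f(n+d)$, where $f(n)=\Pi1_{(n,P)=1}-1$. Since $f^2=(\Pi-2)f+\Pi-1$, removing the tuples with a repeated entry gives, for integers $t$,
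\begin{gather}
R_2(t)=V_2(t)-(\Pi-1)t+O(1),\qquad R_3(t)=R(t)+O(1),\notag\\
R(t):=V_3(t)-3\Pi V_2(t)+6V_2(t)+2(\Pi-1)(\Pi-2)t.\label{eq:R}
\end{gather}

Let $r(n)=\mu(n)^2\prod_{p\mid n}(p^2-3p+3)^{-1}$ and $\kappa_p=1+(p-1)^{-3}$. Note that $n^2r(n)\le(n/\phi(n))^3$. For any integers $d_1,d_2,d_3$, distinct or not,
\begin{equation}\label{eq:local}
\frac{1-\nu_p/p}{(1-1/p)^3}=\kappa_p\Big(1+r(p)\sum_{i<j}c_p(d_i-d_j)-p\,r(p)1_{d_1\equiv d_2\equiv d_3\bmod p}\Big).
\end{equation}
Put $\kappa=\prod_{p\mid P}\kappa_p$. For $gxyz\mid P$ put $\lambda=\lambda(g,x,y,z)=\kappa\mu(g)g^2r(gxyz)$, and let $\sum\lambda\cdots$ denote a sum over all such $g,x,y,z$.

By a \emph{triple} we mean three distinct rationals $\theta_1,\theta_2,\theta_3$ whose reduced denominators $x,y,z$ are pairwise coprime, taken up to a common integer translation. Write $\theta_{ij}=\theta_i-\theta_j$ and $E_T(\theta)=\sin(\pi T\theta)/(\pi\theta)$. Define
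\[
S_3(x,y,z;T)=\sum E_T(\theta_{12})E_T(\theta_{23})E_T(\theta_{31}),\qquad S_2(m;T)=\sum E_T(\theta)^2 .
\]
The first sum is over triples with denominators $x,y,z$, and the second is over nonzero rationals with denominator $m$. Both converge absolutely. We have
\begin{equation}\label{eq:expand}
V_3(t)=\sum\lambda S_3\Big(x,y,z;\frac tg\Big),\quad
\Pi V_2(t)=\sum\lambda\phi(x)S_2\Big(yz;\frac tg\Big),\quad
\Pi^2=\sum\lambda\frac{\phi(xyz)}g .
\end{equation}
To see this, multiply \eqref{eq:local} over $p\mid P$ and sum against $(t-\operatorname{diam}d)_+$ over $d\in\Z^3/\Z(1,1,1)$. This gives the uncentered third moment. The weight has Fourier transform $\prod_iE_t(\xi_i)$ on the plane $\sum\xi_i=0$. We rescale by $g$ and apply Poisson summation; centering deletes exactly the frequencies with some $\xi_i=0$. The other two identities come in the same way from the terms $d_2=d_3$ and $d_1=d_2=d_3$.

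Let $\Theta(u)=\int_0^u2\{v\}\,dv$, so that $0\le\Theta(u)\le\min(u,u^2)$ and $\Theta(u)=u+O(1)$. The Fourier series of $\{u\}(1-\{u\})$ gives
\begin{equation}\label{eq:S2}
S_2(m;T)=\phi(m)T-\sum_{d\mid m}\mu(m/d)d^2\Theta(T/d).
\end{equation}
We also have $V_2(t)=\sum_{m\mid P}\phi(m)^{-2}S_2(m;t)$. Hence $V_2$ has Lipschitz constant $O(\LL)$.

A \emph{box} is a range $x\sim X$, $y\sim Y$, $z\sim Z$. A triple has \emph{shape} $(\delta,\delta')$ if $\max|\theta_{ij}|\sim\delta$ and $\min|\theta_{ij}|\sim\delta'$, where $i\ne j$.

\begin{lemma}\label{lem:count}
Fix a box and a shape, with $X,Y,Z,\delta\le H^8$.
\begin{enumerate}
\item[(i)] There are $O((XYZ)^2\delta\delta')$ triples. This holds without the size restriction.
\item[(ii)] Suppose that two of $X,Y,Z$ are $\gg\Lambda$, and let $I$ be an interval of length $O(\delta/\Lambda)$. Then the sum of $|\theta_{23}|/\delta$ over the triples with $\theta_{23}\in I$ is $O(\LL\Lambda^{-1/4}(XYZ)^2\delta\delta')$.
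\end{enumerate}
\end{lemma}

\begin{proof}
Consider two distinct rationals with coprime denominators $m\sim M$ and $m'\sim M'$, where $M\ge M'$. Up to translation they are determined by $m$, $m'$ and the numerator $a\neq0$ of their difference $a/(mm')$. So $O((MM')^2\delta)$ such pairs have difference $O(\delta)$. If the difference must also lie in an interval $I'$, each choice of $a$ and $m'$ leaves $O(1+|I'|M^2M'/|a|)$ values of $m$. The number of pairs is then
\begin{equation}\label{eq:pairs}
\ll\LL(MM')^2(|I'|+\delta/M).
\end{equation}

For (i), set aside the member of the closest pair with the larger denominator, say $\sim M$. Then $M^2\delta'\gg1$. Choose the other two points first. By the spacing of fractions, the last point has $O(1+M^2\delta')=O(M^2\delta')$ positions.

For (ii), suppose first that $\delta'\le\delta\Lambda^{-1/4}$. If $\theta_2,\theta_3$ is the closest pair, the weight $|\theta_{23}|/\delta$ supplies the saving. Otherwise count as in (i). The first two points now have their difference in a fixed interval of length $O(\delta\Lambda^{-1/4})$, and \eqref{eq:pairs} supplies the saving.

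If $\delta'>\delta\Lambda^{-1/4}$, it is enough to show that there are $O(\LL\Lambda^{-1/2}(XYZ)^2\delta^2)$ triples with $\theta_{23}\in I$. When $X^2\delta\ge\Lambda^{-1/2}$, there are $O(\LL(YZ)^2\delta/\Lambda)$ pairs $\theta_2,\theta_3$, and then $O(\Lambda^{1/2}X^2\delta)$ choices of $\theta_1$. When $X^2\delta<\Lambda^{-1/2}$, we have $Y^2\delta\gg\Lambda^{1/2}$ because $XY\delta\gg1$. There are $O((XZ)^2\delta)$ pairs $\theta_1,\theta_3$, and then $O(1+Y^2\delta/\Lambda)=O(\Lambda^{-1/2}Y^2\delta)$ choices of $\theta_2$.
\end{proof}

A triple of shape $(\delta,\delta')$ contributes $O(\delta^{-2}\delta'^{-1})$ to $S_3$. Thus, in a box with $X,Y,Z\le H^6$ and for $\delta_0\le H^7$,
\begin{equation}\label{eq:tail}
\sum_{x,y,z}r(xyz)\Big(\sum_{\max|\theta_{ij}|\ge\delta_0}|E_T(\theta_{12})E_T(\theta_{23})E_T(\theta_{31})|+\phi(x)\sum_{|\theta|\ge\delta_0}E_T(\theta)^2\Big)\ll\frac{\LL^2}{\delta_0}.
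\end{equation}
Here $\theta$ has denominator $yz$, and the second inner sum is $O(yz/\delta_0)$.

The next lemma shows that the point with the largest denominator may often be treated as uniformly distributed. Put
\[
U(x,y,z;T)=S_3(x,y,z;T)-\phi(x)S_2(yz;T).
\]

\begin{lemma}\label{lem:sieve}
Let $g\mid P$, $X\ge Y\ge Z$ and $0<T\le XZ$. Then
\[
\sum_{y\sim Y,\ z\sim Z}r(yz)\Big|\sum_{\substack{x\sim X,\ x>\max(y,z)\\ gxyz\mid P}}r(x)U(x,y,z;T)\Big|\ll T\Big(\frac T{XZ}\Big)^{1/2}(\log2X)^C.
\]
\end{lemma}

\begin{proof}
In this proof $\lesssim$ hides a factor $(\log2X)^C$. Since $|c_x(j)|\le(x,j)$,
\begin{equation}\label{eq:ram}
\sum_{x\sim X}\tau(x)r(x)|c_x(j)|\lesssim\tau(|j|)^2/X\qquad(j\ne0).
\end{equation}
If $y=z=1$, then $U=\sum_{0<|j|<T}c_x(j)w(j)$. Here $w(j)$ is the integral of $\#(\Z\cap(s,s+T])-T$ over those $s$ for which $0,j\in(s,s+T]$. As $|w(j)|\le T$, the result follows from \eqref{eq:ram}.

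If $yz>1$, the $\theta_i$ are automatically distinct. Then $U$ is the piecewise linear interpolation of its values at integers $n\ge0$, which are
\[
\sum_{\substack{d\in[1,n]^3\\ d_2\ne d_3}}c_x(d_2-d_3)c_y(d_3-d_1)c_z(d_1-d_2).
\]
These vanish for $n\le1$, so we need only consider $2\le n\le2T$. Fix $d_3$, put $j=d_2-d_3$, expand $c_y$ and $c_z$, and sum over $d_1$. It suffices to show that
\begin{equation}\label{eq:ls}
\sum_{y,z}r(yz)\sum_{\theta_2,\theta_3\bmod1}\frac1{\|\theta_{23}\|}\Big|\sum_xr(x)\sum_jc_x(j)e(-j\theta_3)\Big|\lesssim\Big(\frac n{XZ}\Big)^{1/2},
\end{equation}
where $j$ runs over a fixed set of nonzero integers in $[-n,n]$.

We remove the dependence of the $x$-sum on $y$ and $z$. Split its range into $O(\log2X)$ intervals of the form $I=[i2^s,(i+1)2^s)$, and detect $(x,yz)=1$ by M\"obius inversion. By Cauchy--Schwarz the absolute value is $\lesssim(\tau(yz)G(\theta_3))^{1/2}$, where
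\[
G(\theta)=\sum_{b\ge1}\sum_{I\subseteq[X,2X)}\Big|\sum_je(-j\theta)\sum_{\substack{x\in I,\ b\mid x\\ gx\mid P}}r(x)c_x(j)\Big|^2 .
\]
Each $x$ occurs for $O(\tau(x)\log2X)$ pairs $(b,I)$. So the large sieve and \eqref{eq:ram} give $\sum_{z\sim Z}\sum_{\theta_3}G(\theta_3)\lesssim(n+Z^2)n/X^2$. We also have
\[
\sum_{y,z}\tau(yz)r(yz)\sum_{\theta_2,\theta_3}\|\theta_{23}\|^{-1}\lesssim1,\qquad
\sum_yr(y)\sum_{\theta_2}\|\theta_{23}\|^{-1}\lesssim1 .
\]
The first bound follows on writing $\theta_{23}=a/(yz)$. The second holds for each $\theta_3$, since $\theta_3$ and the points $\theta_2$ are $(2Y)^{-2}$-spaced. By Cauchy--Schwarz, the left side of \eqref{eq:ls} is $\lesssim((n+Z^2)n)^{1/2}/(XZ)$. This is enough, because $Z\le X$ and $n\le2XZ$.
\end{proof}

We quote the following consequence of Vinogradov's method, which is derived from \cite[Theorem 1]{Kar} in \cite[Lemma 3.2]{U}. For $N,|\rho|\ge4$, real $\alpha$, and an interval $I\subseteq[N,2N]$,
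\[
\sum_{n+\alpha\in I}e\Big(\frac\rho{n+\alpha}\Big)\ll N\exp\Big(-c\frac{(\log N)^3}{(\log|\rho|)^2}\Big)+\frac{N^2}{|\rho|}+1,
\]
with absolute constants. In particular, for $N\ge W^{1/10}$ and $0<|\rho|\le H^{30}$,
\begin{equation}\label{eq:vin}
\sum_{n+\alpha\in I}e\Big(\frac\rho{n+\alpha}\Big)\ll N\Big(\frac1\Lambda+\frac N{|\rho|}\Big).
\end{equation}

\begin{lemma}\label{lem:exp}
Let $I\subseteq[N,2N]$ be an interval, let $m,|\rho|\le H^{30}$, and put $\mu_m^*(g)=\mu(g)g^2r(g)1_{(g,m)=1}$.
\begin{enumerate}
\item[(i)] If $N\ge\exp(\ell^3)$, then $\sum_{g\le N}\mu_m^*(g)\ll N\Lambda^{-3}$.
\item[(ii)] If $N\gg W$ and $|\rho|\gg\Lambda N$, then $\sum_{g\in I}\mu_m^*(g)e(\rho/g)\ll N\LL^C\Lambda^{-1/2}$.
\item[(iii)] Let $f=\prod_{p\le\Lambda}f_p$, where $f_p$ has period $p^2$, satisfies $|f_p|\le1+O(1/p)$, and is constant outside $O(1)$ classes modulo $p$. If $N\gg W$, then
\[
\sum_{n+\alpha\in I}f(n)e\Big(\frac\rho{n+\alpha}\Big)\ll N\ell^C\Big(\frac1\Lambda+\frac N{|\rho|}\Big).
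\]
\end{enumerate}
\end{lemma}

\begin{proof}
Comparing Euler factors gives $\mu_m^*=\mu*b$, where $\sum_d|b(d)|d^{-1+1/\ell}\ll\ell^C$. The terms $d>\sqrt N$ contribute $O(\ell^CN^{1-1/(2\ell)})$ to (i) and (ii), which is acceptable. Part (i) now follows from the prime number theorem.

For (ii) we may replace $\mu_m^*$ by $\mu$, with $N\gg W^{1/2}$ and $\rho/N$ unchanged. Apply Vaughan's identity with both parameters $N^{1/4}$. The Type I sums are $O(N\LL^C/\Lambda)$ by \eqref{eq:vin}. In a Type II sum over $u\sim M$ and $v\asymp N/M$, Cauchy--Schwarz produces the sums $\sum_ve(\rho(u'-u)/(uu'v))$. For $u\ne u'$, \eqref{eq:vin} bounds these by $O(N/(\Lambda|u-u'|))$. So the Type II sums are $O(N\LL^C\Lambda^{-1/2})$.

For (iii), write $f_p=\gamma_p+\epsilon_p$, with $\gamma_p$ constant and $\epsilon_p$ supported on $O(1)$ classes modulo $p$. Put $\epsilon_d=\prod_{p\mid d}\epsilon_p$ and $s=\lceil\ell^2\rceil$. Expand the product, and group the terms with at least $s$ factors $\epsilon_p$ according to their $s$ smallest primes. This gives
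\[
f=\sum_{\omega(d)<s}\epsilon_d\prod_{p\nmid d}\gamma_p+O\Big(\ell^C\sum_{\omega(d)=s}|\epsilon_d|\Big).
\]
Here $d\le\exp(O(\ell^3))$, and $|\epsilon_d|$ has mean at most $C^{\omega(d)}/d$. The error term contributes $\ll N\ell^C(C\log\log\Lambda)^s/s!\ll N/\Lambda$. In the other terms, split $n$ into classes modulo $d^2$ and apply \eqref{eq:vin}.
\end{proof}

\subsection{Evaluating long increments}

\begin{proposition}\label{prop:long}
On $[H,3H]$, the function $R(t)-\frac94\LL^2t$ is the sum of a tame function and $O(H\Lambda^{-2})$.
\end{proposition}

\begin{proof}
Write $\approx$ for equality up to a tame function and $O(H\Lambda^{-2})$, and put $K=\Lambda^5$. The terms of \eqref{eq:expand} with $x=y=z=1$ are tame, since $S_3(1,1,1;T)=\{T\}(1-\{T\})(1-2\{T\})$ and $\sum_{g\mid P}gr(g)\ll\LL$. In every other term the largest of $x,y,z$ is unique.

\emph{Step 1.} We show that
\begin{equation}\label{eq:step1}
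\sum_{x>\max(y,z)}\lambda\,U(x,y,z;t/g)\approx0 .
\end{equation}
By symmetry we consider boxes with $X\ge Y\ge Z$. By Lemma \ref{lem:sieve}, the terms with $gXZ>HK$ contribute $O(H\LL^CK^{-1/2})$. Among the others, those with $gYZ\le H/K$ contribute $O(H\LL^C/K)$, by \eqref{eq:tail} with $\delta_0=1/(4YZ)$. We are left with
\[
G_1:=\frac H{KYZ}<g\le G_2:=\frac{HK}{XZ}.
\]
This forces $X/Y\le K^2$, and we have $G_2/G_1\le K^2$. By \eqref{eq:tail} we may also delete the terms of $S_3$ and $S_2$ containing a distance larger than $K^2/(YZ)$.

Let $F(T)$ be one of the remaining summands of $U$, and put $\|F'\|=\sup_{T\le3KYZ}|F'(T)|$. For a triple of shape $(\delta,\delta')$ we have $\|F'\|\ll\delta^{-1}\min(KYZ,1/\delta')$. For a term $\phi(x)E_T(\theta)^2$ we have $\|F'\|\ll x/|\theta|$. Only $O(\ell)$ values of $\delta$ occur, so Lemma \ref{lem:count}(i) gives, in each box,
\begin{equation}\label{eq:Fprime}
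\sum r(xyz)\|F'\|\ll\ell^C .
\end{equation}
There are $O(\LL\ell^4)$ nonempty boxes with $G_1\le\exp(\ell^3)$. By \eqref{eq:Fprime} each contributes a function of $t$ with Lipschitz constant $O(\ell^C)$, so their sum is tame. In the other boxes we sum over $g$ first. Since $F(0)=0$, partial summation and Lemma \ref{lem:exp}(i) give
\[
\sum_{G_1<g\le G_2}\mu^*_{xyz}(g)F(t/g)\ll H\ell\Lambda^{-3}\|F'\|.
\]
Together with \eqref{eq:Fprime}, this proves \eqref{eq:step1}.

\emph{Step 2.} By \eqref{eq:R}, \eqref{eq:expand} and \eqref{eq:step1},
\[
R(t)\approx2\Pi^2t-3\sum_{x\le\max(y,z)}\lambda\phi(x)S_2(yz;t/g).
\]
By symmetry, $\sum_{x\le\max(y,z)}\lambda\phi(xyz)/g=\frac23\Pi^2+O(\LL)$. So \eqref{eq:S2} yields
\begin{equation}\label{eq:b}
R(t)\approx3\sum_nb(n)\,n\Theta(t/n),\qquad
b(n)=\sum_{x\le\max(y,z)}\frac{\lambda\phi(x)}g\sum_{\substack{d\mid yz\\ gd=n}}\mu\Big(\frac{yz}d\Big)d .
\end{equation}
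Trivially $b(n)\ll\LL\tau(n)^4/n$. We claim that, for $H/K\le N\le HK$,
\begin{equation}\label{eq:bsum}
\sum_{n\le N}b(n)=Q(\log N)+O(\Lambda^{-3}),
\end{equation}
where $Q$ is a quadratic polynomial with leading coefficient $\frac34$ and other coefficients $O(\ell^C)$.

Grant this for now. For $n\le H/K$ we use $n\Theta(t/n)=t+O(n)$, and for $n>HK$ we use $n\Theta(t/n)\le t^2/n$. In between, $n\Theta(t/n)$ has total variation $O(H\ell)$, and we sum by parts. This gives
\[
R(t)\approx3tQ(\log(H/K))+3\int_{H/K}^{HK}\Theta(t/u)Q'(\log u)\,du .
\]
The right side has derivative $\frac94\LL^2+O(\LL\ell^C)$, as required.

\emph{Step 3.} It remains to prove \eqref{eq:bsum}. Replace $y,z$ by $yy',zz'$, where now $d=yz$. The left side becomes the sum of
\[
\Upsilon=\kappa\,\mu(gy'z')\,gyz\,\phi(x)\,r(gxyzy'z')\,1_{gxyzy'z'\mid P}
\]
over $gyz\le N$ and $x\le\max(yy',zz')$. Write $\Upsilon=\Upsilon_0*\upsilon$ as a convolution in six variables, where $\Upsilon_0=1_{y'=z'=1}\,\mu(g)/(gxyz)$, restricted to $H^6$-smooth arguments. With one indeterminate $s_g,s_x,\dots$ for each variable, the Euler factor of $\upsilon$ at $p\mid P$ is
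\[
\kappa_p\Big(1+r(p)\big(p(s_y+s_z-s_g)+(p-1)s_x-s_{y'}-s_{z'}\big)\Big)\frac{(1-s_x/p)(1-s_y/p)(1-s_z/p)}{1-s_g/p}.
\]
Its coefficients of degree $j\ge1$ are $O(p^{-\max(2,j)})$, and it equals $1$ when all the indeterminates equal $1$. Let $|\mathbf e|$ denote the product of the entries of a $6$-tuple $\mathbf e$. Then $\sum\upsilon(\mathbf e)=1$ and $\sum|\upsilon(\mathbf e)||\mathbf e|^{1/4}\ll1$. Since $\sum|\Upsilon_0|\ll\LL^4$, we may discard the terms $|\mathbf e|>\Lambda^{16}$.

It therefore suffices to prove a formula of the shape \eqref{eq:bsum} for
\[
\sum_{g\le N}\frac{\mu(g)}g\Sigma\Big(\frac Ng\Big),\qquad
\Sigma(u)=\sum_{yz\le u}\frac1{yz}\sum_{x\le\max(\alpha y,\alpha'z)}\frac1x,
\]
whenever $\log\alpha$, $\log\alpha'$ and $\log(N/H)$ are $O(\ell)$. The part of $\Sigma(u)$ with $\alpha y>\alpha'z$ is
\[
\sum_{z\le\sqrt{u\alpha/\alpha'}}\frac{\Phi(u/z)-\Phi(\alpha'z/\alpha)}z,\qquad\Phi(v)=\sum_{y\le v}\frac1y\sum_{x\le\alpha y}\frac1x .
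\]
Here $\Phi(v)=\frac12(\log v)^2+a_1\log v+a_0+O(\ell^2\min(1,\Lambda^Cv^{-1/2}))$, with $a_i\ll\ell^2$. The other part is symmetrical, and $2\int_0^{1/2}\frac12((1-s)^2-s^2)\,ds=\frac14$. Hence for $u\ge H^{1/3}$ the sum $\Sigma(u)$ is, up to $O(u^{-1/5})$, a cubic in $\log u$ with leading coefficient $\frac14$ and other coefficients $O(\ell^C)$.

We use this for $g\le\sqrt H$. By the prime number theorem, $\sum_{g\le\sqrt H}\mu(g)(\log g)^j/g$ is a constant plus $O(e^{-c\sqrt\LL})$. The constant is $0$ for $j=0$ and $-1$ for $j=1$. So we obtain a quadratic with leading coefficient $\frac34$. The terms with $g>\sqrt H$ contribute $O(\LL^3e^{-c\sqrt\LL})$, on summing over $g$ first.
\end{proof}

\subsection{Passing to short increments}\label{sec:pass}

Let $J_1=H/\Lambda^2$. Proposition \ref{prop:long} and \eqref{eq:MS} prove the asymptotic estimates of Theorem \ref{thm:three} for $J\ge J_1$. For $1\le J\le J_1$ put $\nabla=\Delta_J-\Delta_{J_1}$. This operator kills linear functions, and we must show that
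\begin{equation}\label{eq:goal}
\nabla R(h)\ll\LL\ell^C,\qquad\nabla V_2(h)\ll\ell^C .
\end{equation}

Let $\Omega\asymp H^5$ be a power of $2$. We claim that $R=R^\flat+6V_2+(\text{a linear function})+O(1)$, where
\[
R^\flat(t)=\sum_{g,x,y,z<\Omega}\lambda\big(S_3(x,y,z;t/g)-3\phi(x)S_2(yz;t/g)\big).
\]
Symmetrize the omitted terms in $x,y,z$ and let $x$ be the largest, so that $gx\ge\Omega$. The summand is then $\lambda(U-\phi(y)S_2(xz)-\phi(z)S_2(xy))$. For $x>1$, Lemma \ref{lem:sieve} shows that the terms $U$ contribute $O(1)$. For the rest we use $S_2(m;T)=\phi(m)T+O(\tau(m)T^2)$ and $S_3(1,1,1;T)=T+O(T^2)$. The errors total $O(1)$, and the linear function has slope $O(\LL^4)$.

By \eqref{eq:tail}, we may delete from $R^\flat$ any terms with a distance larger than $H^7$, at a cost of $O(1)$. Now use
\begin{equation}\label{eq:trig}
E_T(\theta_{12})E_T(\theta_{23})E_T(\theta_{31})=-\frac{\sin2\pi T\theta_{12}+\sin2\pi T\theta_{23}+\sin2\pi T\theta_{31}}{4\pi^3\theta_{12}\theta_{23}\theta_{31}}
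\end{equation}
and $E_T(\theta)^2=(1-\cos2\pi T\theta)/(2\pi^2\theta^2)$. Up to a constant, $R^\flat(t)$ becomes a finite sum of terms $c\,e(t\xi)$. We call $|c\xi|$ the \emph{mass} of such a term. By symmetry there are two kinds:
\begin{itemize}
\item \emph{triple terms}, with $\xi=\pm\theta_{23}/g$ and $c\xi$ a constant multiple of $\lambda/(g\theta_{12}\theta_{31})$;
\item \emph{pair terms}, with $\xi=a/(gyz)$, $(a,yz)=1$, and $c\xi$ a constant multiple of $\lambda\phi(x)yz/(ga)$.
\end{itemize}
Their masses are respectively
\begin{equation}\label{eq:mass}
\ll\frac{\ell^C}{g(XYZ)^2\delta\delta'}\cdot\frac{|\theta_{23}|}\delta\qquad\text{and}\qquad\ll\frac{\ell^C}{gxyz|a|}.
\end{equation}
By Lemma \ref{lem:count}(i), the total mass is $O(\LL^6\ell^C)$. This proves that $\Delta_1R_3(h)\ll\LL^7$.

The operator $\nabla$ multiplies $e(t\xi)$ by a factor that is
\begin{equation}\label{eq:mult}
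\ll|\xi|\min\big(1,\ J_1|\xi|,\ (J|\xi|)^{-1}\big).
\end{equation}
So the terms with $|\xi|<\Lambda/H$ contribute $O(1)$ to $\nabla R^\flat$.

The same reductions apply to $V_2(t)=\sum_{y\mid P}\phi(y)^{-2}S_2(y;t)$. It has only pair terms, with $g=x=z=1$ and with $\phi(y)^{-2}$ in place of $r(y)$. It is covered by the treatment of pair terms below.

\subsection{Bounding the high frequencies: $J=1$ and almost all $h$}

Call a pair term \emph{small} if $g,y,z\le\Lambda$. Call a triple term small if $g$ and two of $x,y,z$ are at most $\Lambda$.

We bound the small terms for every $h$, before deleting any distances or frequencies. By \eqref{eq:S2}, the small pair terms have Lipschitz constant $O(\LL\ell^C)$. The factor $\LL$ comes from the sum over $x$, and is absent for $V_2$.

For the small triple terms, suppose that $y,z\le\Lambda$. By \eqref{eq:tail}, any collection of them having a distance above $\Lambda^2$ contributes $O(1)$. Those with $x\le\Lambda^2$ and all distances at most $\Lambda^2$ have total mass $O(\ell^C)$. There remain the terms with $x>\Lambda^2$ and $|\theta_{23}|\le\Lambda^2$. We have
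\[
\frac1{\theta_{12}\theta_{31}}=-\frac1{\theta_{23}}\Big(\frac1{\theta_{12}}+\frac1{\theta_{31}}\Big).
\]
So the $T$-derivative of \eqref{eq:trig} is $\theta_{23}^{-1}$ times a combination of the functions $e(\sigma\theta_1)/(\theta_1-\theta_j)$, where $\sigma\in\{0,\pm T\}$ and $j\in\{2,3\}$. The coefficients are bounded and independent of $\theta_1$. The partial sums of $\sum\sin(n\alpha)/n$ are uniformly bounded. Hence all sufficiently long symmetric partial sums satisfy
\[
\sum_{\theta_1\in d^{-1}\Z,\ \theta_1\ne\theta_j}\frac{e(\sigma\theta_1)}{\theta_1-\theta_j}\ll\frac d{\|d\theta_j\|},
\]
where $1/\|d\theta_j\|$ is read as $1$ if $d\theta_j\in\Z$. We pick out the denominator $x=db$ by M\"obius inversion. Since $\theta_j$ has denominator at most $\Lambda$,
\[
\sum_{\Lambda^2<db<\Omega}\frac{r(db)\,d}{\|d\theta_j\|}\ll\LL\ell^C .
\]
Indeed, for $d>\Lambda$ we average $1/\|d\theta_j\|$ over complete periods, and for $d\le\Lambda$ we use $\sum_{b>\Lambda}b^{-2}\ll1/\Lambda$. The remaining sum of $gr(g)r(yz)/|\theta_{23}|$ is $O(\ell^C)$. So these terms form a tame function.

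Now consider the terms that are not small. By \eqref{eq:mult} we may suppose that $\Lambda/H\le|\xi|\le\Lambda^{1/8}$. We claim that the terms with $\xi$ in a given interval $I$ of length $1/H$ have mass $O(\LL^C\Lambda^{-1/4})$.

If $g>\Lambda$, fix the other variables. The condition $\xi\in I$ confines $g$ to an interval of relative length $O(1/\Lambda)$, and the claim follows from \eqref{eq:mass}. The same argument handles pair terms with $y>\Lambda$ or $z>\Lambda$. In the remaining triple terms two denominators exceed $\Lambda$, and $\theta_{23}$ lies in an interval of length $g/H\ll\delta/\Lambda$. So Lemma \ref{lem:count}(ii) and \eqref{eq:mass} apply.

Majorize $[H,2H]$ by a function whose Fourier transform is supported in $[-1/H,1/H]$. The mean square over $h$ of the contribution of these terms to $\nabla R^\flat(h)$ is then
\[
\ll\sum_{\|\xi-\xi'\|\le1/H}|c\xi|\,|c'\xi'|\ll\LL^C\cdot\Lambda^{1/8}\cdot\Lambda^{-1/4}\ll\LL^{-A}.
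\]
By Chebyshev's inequality, \eqref{eq:goal} holds for all but $O(H\LL^{-A})$ values of $h$.

\subsection{Bounding the high frequencies: $J\ge W^{10}$ and all $h$}

By \eqref{eq:mult}, only the terms with $\Lambda/H\le|\xi|\le\Lambda/J$ matter. A difference quotient is an average of the derivative. So it suffices to prove, for every $t$, that
\begin{equation}\label{eq:osc}
\sum_{\Lambda/H\le|\xi|\le\Lambda/J}c\,\xi\,e(t\xi)\ll\LL^C\Lambda^{-1/2}.
\end{equation}
For the terms with $g\ge W$, we sum over $g$ using Lemma \ref{lem:exp}(ii). From now on fix $g<W$, and put $T=t/g$.

Consider the triple terms in one box with $|\theta_{12}|\sim\eta$ and $|\theta_{31}|\sim\delta$. By symmetry we take $\eta\le\delta$. We have $|\theta_{23}|\le\Lambda W^{-9}$, so the terms with $\delta>W^{-8}$ have negligible mass by \eqref{eq:mass}. Thus we may assume that
\[
\delta\le W^{-8},\qquad T\delta\gg T|\theta_{23}|\ge\Lambda .
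\]
There are $O(\mathcal N)$ triples, where $\mathcal N=(XYZ)^2\delta\eta$. We must show that
\begin{equation}\label{eq:lines}
\sum_{(xyz,g)=1}(xyz)^2r(xyz)\,w\,e(T\theta_{23})\ll\mathcal N\LL^C\Lambda^{-1/2},\qquad w=\frac{\mathcal N}{(xyz)^2\theta_{12}\theta_{31}}\ll1 .
\end{equation}
Write $\theta_{23}=a_1/(yz)$, $\theta_{31}=a_2/(zx)$ and $\theta_{12}=a_3/(xy)$. The triples correspond bijectively to the solutions of
\[
a_1x+a_2y+a_3z=0
\]
in which $a_i\ne0$, these three fractions are reduced, and $x,y,z$ are pairwise coprime.

We first replace $(xyz)^2r(xyz)$ by the product of its factors at the primes $p\le\Lambda$. The relative error is $O(\LL/\Lambda)$, unless $p^2\mid xyz$ for some $p>\Lambda$. In that case $p^2$ divides an entry of $(n_1,n_2,n_3)=(a_1x,a_2y,a_3z)$. These vectors have sum zero and nonzero entries, with $n_1,n_2\ll XYZ\delta$ and $n_3\ll XYZ\eta$. Fixing $n_3$ first, we see that $O(\mathcal N/\Lambda)$ of them have such an entry. By H\"older's inequality, the sum of $\prod_i\tau(|n_i|)^2$ over all of them is $O(\mathcal N\LL^C)$. So by Cauchy--Schwarz only $O(\mathcal N\LL^C\Lambda^{-1/2})$ triples are affected.

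Next we partition the triples into \emph{lines}, each parametrized by an integer $n$. On each line the following will hold.
\begin{itemize}
\item The denominators are linear in $n$.
\item We have $T\theta_{23}=\text{const}+\rho/(n+\alpha)$, where $N\le n+\alpha\le2N$ and $N\gg W$.
\item The coprimality conditions say that $O(1)$ linear functions of $n$ are coprime to fixed nonzero integers of size $H^{O(1)}$.
\end{itemize}
The size conditions then cut out $O(1)$ intervals of $n$, on which $w$ has bounded variation. We ignore lines that contain no admissible triple. On the others, dropping the coprimality conditions at primes $p>\Lambda$ adds $O(\LL N/\Lambda)$ values of $n$. By Lemma \ref{lem:exp}(iii), a line therefore contributes
\begin{equation}\label{eq:oneline}
\ll N\LL^C\big(\Lambda^{-1}+N/|\rho|\big).
\end{equation}

\emph{Case 1: $Z\delta\le1/W$.} Fix $z,a_1,a_2,a_3$, and put $d=(a_1,a_2)$, which divides $a_3$. Then $(x,y)$ runs along a line with step $(a_2/d,-a_1/d)$. The condition $(x,y)=1$ follows from $(x,a_3z)=1$. We have $N=dY/|a_1|\gg1/(Z\delta)\ge W$ and $|\rho|/N\gg\Lambda$. Since $a_2\ll XZ\delta$ and $a_3\ll XY\eta$, the sum of $N$ over all lines is
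\[
\ll\sum_dZ\cdot\frac{XZ\delta}d\cdot\frac{XY\eta}d\cdot Y\LL\ll\mathcal N\LL .
\]
So \eqref{eq:oneline} gives \eqref{eq:lines}.

\emph{Case 2: $Z\delta>1/W$.} Fix $\theta_1$ and $\theta_2$, in one of $O((XY)^2\eta)$ ways, and put $V=1/(W^2\delta)<Z/W$. Suppose that some reduced fraction $u/v$ with $v\le V$ lies within $2\delta$ of $\theta_2$. Choose $u^*,v^*$ with $vu^*-uv^*=1$. Writing $\theta_3=b/z$ and $(z,b)=n(v,u)+m(v^*,u^*)$, we have
\[
\theta_3=\frac uv+\frac m{vz},\qquad(n,m)=1,\qquad0<|m|\ll vZ\delta .
\]
Each $m$ gives a line with $N=Z/v\ge W$ and $|\rho|/N=T|m|/(vZ)$. Summing \eqref{eq:oneline} over $m$ gives $\ll\LL^C(Z^2\delta/\Lambda+Z^2/T)\ll\LL^CZ^2\delta/\Lambda$, which is acceptable.

Suppose instead that there is no such fraction. Then $x,y>V$. By Dirichlet's theorem, $\theta_2$ is within $1/(v_0V)$ of a fraction with denominator $v_0\le V$, and necessarily $v_0<W^2$. So $\theta_1$ and $\theta_2$ lie, modulo $1$, in $W^4$ intervals of length $O(1/V)$. Choose first the one with the smaller denominator, then the other, and then $\theta_3$. By spacing, there are $O(\mathcal NW^4/V)=O(\mathcal N/W^2)$ such triples. This proves \eqref{eq:lines}.

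Finally, a pair term in \eqref{eq:osc} with $g<W$ has $yz\ge W^8$. Fix all the variables except the larger of $y$ and $z$. This is a line with $|\rho|/N\gg\Lambda$, on which $O(N/\Lambda)$ values are divisible by the square of a prime $p>\Lambda$. So \eqref{eq:oneline} applies again. This proves \eqref{eq:osc}, and completes the proof of Theorem \ref{thm:three}.

\section{Higher odd moments: Proofs of Theorems \ref{thm:cum} and \ref{thm:main}}\label{sec:higher}

From now on implied constants may depend on $k$ and $\ep$, and on $q$ in the function field case.

\subsection{Cumulants and connected tuples}

This subsection applies to both $\Z$ and $\F_q[t]$. Let $I$ be $\{1,\dots,h\}$ or $\{d:\deg d<h\}$ respectively, and put $N=\#I$. In $\F_q[t]$ we write $|m|=q^{\deg m}$, take denominators monic, and use the usual character $e(\cdot)$, as in \cite[Section 3]{K}.

Let $\xi_i=a_i/m_i$, for $1\le i\le j$, be reduced fractions modulo $1$ with sum zero. A \emph{circuit} is a minimal nonempty set $S$ of indices with $\sum_{i\in S}\xi_i=0$. The tuple is \emph{connected} if the indices cannot be split into two nonempty parts so that each circuit lies within one part. It is \emph{minimal} if the whole index set is a circuit. If $j\ge2$, a connected tuple has no zero entry.

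\begin{lemma}\label{lem:reduce}
We have
\begin{equation}\label{eq:red1}
K_k\ll N^\ep\Big(N+\sum_{j=2}^k\sum_\xi\prod_{i=1}^j\frac1{|m_i|}\Big|\sum_{d\in I}e(d\xi_i)\Big|\Big),
\end{equation}
where $\xi$ runs over connected $j$-tuples with squarefree denominators $|m_i|\le N^{10k^2}$. Over $\Z$ we also have
\begin{equation}\label{eq:red2}
K_k(h+1)-K_k(h)\ll h^\ep\Big(1+\sum_{j=2}^k\sum_\xi\frac1{m_1}\prod_{i=2}^j\frac{\min(h,\|\xi_i\|^{-1})}{m_i}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\E$ denote the mean of a periodic function of $n$, and put
\[
f(n)=\sum_{1<|m|\le N^{10k}}\frac{\mu(m)}{\phi(m)}c_m(n).
\]
For distinct $d_1,\dots,d_j$ of size $O(N)$, expanding the Euler product gives
\[
\Sg_0(\D)=\sum_{|m_i|>1}\E\prod_{i}\frac{\mu(m_i)}{\phi(m_i)}c_{m_i}(n+d_i).
\]
The summand factors over primes. A prime dividing some $m_i$ contributes $O(|p|^{-2})$, unless it divides some $d_i-d_l$, in which case it contributes $O(|p|^{-1})$. Rankin's trick with exponent $\frac12$ gives $\Sg_0(\D)=\E\prod_if(n+d_i)+O(N^{-4k})$. Hence, up to $O(1)$, $K_k/k!$ is the coefficient of $z^k$ in
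\[
\log\E\prod_{d\in I}(1+zf(n+d))=\log\E\exp\Big(\sum_{s\ge1}\frac{(-1)^{s-1}z^s}s\sum_{d\in I}f(n+d)^s\Big).
\]
This coefficient is a fixed linear combination of joint cumulants of at most $k$ of the variables $\sum_{d\in I}f(n+d)^s$, with $s\le k$. The Fourier coefficients of $f^s$ are supported on squarefree denominators $|m|\le N^{10k^2}$. They are bounded by
\[
\prod_{p\mid m}\frac{2^s}{|p|-1}\prod_{|p|\le N^{10k}}\Big(1+\frac{2^s}{|p|-1}\Big)\ll\frac{N^\ep}{|m|}.
\]

Expand the joint cumulants multilinearly. The joint cumulant of $e(n\xi_1),\dots,e(n\xi_j)$ is $O(1)$, and it vanishes unless $\sum\xi_i=0$. It also vanishes if the tuple is not connected. Indeed, every zero-sum set is a disjoint union of circuits, so all the joint moments factor across the two parts. This proves \eqref{eq:red1}.

For \eqref{eq:red2}, use the same $f$ for $h$ and $h+1$. By multilinearity, the difference is a combination of joint cumulants in which one of the intervals is a single point.
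\end{proof}

\subsection{Counting connected tuples}

We now work over $\Z$. Consider tuples with squarefree denominators $m_i\sim M_i\le h^{O(1)}$ and with $\|\xi_i\|\ll1/H_i$, where $1\le H_i\le h$. Nonzero entries force $M_i\gg H_i$. Give each tuple the \emph{weight} $\prod_iH_i/M_i$, and put $H_*=\min_iH_i$.

\begin{lemma}\label{lem:minimal}
For $j\ge2$, the minimal $j$-tuples have total weight $O(H_*h^{\beta_j+\ep})$.
\end{lemma}

\begin{proof}
For $j=2$ there are $O(M_1M_2/\max(H_1,H_2))$ tuples, as required. Let $j\ge3$. For $p\mid m_i$, let $\mathcal A_p$ be the set of indices $l\ne i$ with $p\mid m_l$; it is nonempty. Let $\chi_l(p)$ be $2$ if $\mathcal A_p=\{l\}$, be $1$ if $\{l\}\subsetneq\mathcal A_p$, and be $0$ otherwise. Let $m_{il}$ be the denominator of $\xi_i+\xi_l$, and put $o_{il}=m_im_l/m_{il}$. Then
\begin{equation}\label{eq:overlap}
o_{il}\ge\prod_{p\mid m_i}p^{\chi_l(p)}.
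\end{equation}

\emph{Merging two entries.} Restrict to $o_{il}\sim D$, and replace $\xi_i,\xi_l$ by their sum. This gives a minimal $(j-1)$-tuple, whose new entry has parameters $\min(H_i,H_l)$ and $m_{il}\asymp M_iM_l/D$. Write $m_i=gxy$, $m_l=gxz$ and $m_{il}=gyz$, so that $o_{il}=gx^2$.

Given the merged tuple, there are $O(h^\ep)$ choices of $g,y,z$. The partial fraction of $\xi_i$ with denominator $y$ is then known. What remains is a fraction with denominator $gx$, and such fractions are $\gg1/D$ apart. So there are $O(1+D/\max(H_i,H_l))$ choices of $\xi_i$. Comparing weights, the bound for these $j$-tuples exceeds the bound for $(j-1)$-tuples by a factor
\begin{equation}\label{eq:merge}
\ll h^\ep\big(1+\max(H_i,H_l)/D\big).
\end{equation}

Take $i$ with $H_i$ largest. By \eqref{eq:overlap}, $\prod_{l\ne i}o_{il}\ge m_i^2\gg H_i^2$. So for some $l$ the factor \eqref{eq:merge} is $O(h^{1-2/(j-1)+\ep})$. For $j=3,4,5,6$ this gives the exponents $0,\frac13,\frac56,\frac{43}{30}$, which are at most $\beta_j$. For $j\ge7$ we use induction. Since $\beta_j=\beta_{j-1}+\frac12$, \eqref{eq:merge} lets us assume that $o_{il}<h^{1/2}$ for all $i\neq l$.

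\emph{Choosing the entries in order.} Fix an ordering of the indices. Write $m_i=u_iv_iw_i$, where $u_i$ contains the primes dividing no earlier denominator, and $w_i$ those dividing no later one. Restrict these factors to dyadic ranges. Given the earlier entries, there are $O(h^\ep)$ choices of $v_i$ and $w_i$, and the partial fraction of $\xi_i$ with denominator $w_i$ is determined. By spacing, there are then $O(1+u_i^2v_i/H_i)$ choices of $\xi_i$. We have $\prod u_i=\prod w_i$, and so $\prod u_i^2v_i=\prod m_i$. The total weight is therefore
\begin{equation}\label{eq:order}
\ll h^\ep\prod_i\Big(1+\frac{H_i}{u_i^2v_i}\Big).
\end{equation}
It suffices to show that every tuple has an ordering for which this product is $O(H_*h^{\beta_j})$.

We may assume that $H_*$ is attained twice. Indeed, since $\sum\xi_i=0$, the smallest $H_i$ may be raised to the second smallest, and this does not change the assertion of the lemma.

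Order the indices by independent uniform labels in $[0,1]$. Fix $i$. For $p\mid m_i$, let $s_p$ be $-1$, $0$ or $1$ according as $p$ divides $u_i$, $v_i$ or $w_i$. Choose $0\le\alpha_p\le\log p/\log h$ with $h^{\sum\alpha_p}=\min(H_i,m_i)$. Then
\[
\frac{H_i}{u_i^2v_i}\ll h^{Z_i},\qquad Z_i=\sum_{p\mid m_i}\alpha_ps_p .
\]
Reversing the order changes the sign of $Z_i$, so $\E\max(Z_i,0)=\frac12\E|Z_i|$. We claim that, with $n=|\mathcal A_p|$,
\begin{equation}\label{eq:corr}
\E s_ps_{p'}\le\frac13+\frac1{3n}\sum_{l\in\mathcal A_p}\chi_l(p').
\end{equation}
Suppose that $\mathcal A_p$ and $\mathcal A_{p'}$ are disjoint. Given the label $u$ of $i$, the two variables are independent, and $|u^n-(1-u)^n|\le|2u-1|$. So the expectation is at most $\frac13$. If the sets meet, the expectation is $2/(|\mathcal A_p\cup\mathcal A_{p'}|+1)$. When $\mathcal A_{p'}\subseteq\mathcal A_p$, this is $2/(n+1)$ and the sum in \eqref{eq:corr} is at least $2$. Otherwise it is at most $2/(n+2)$ and the sum is at least $1$. Both cases reduce to $6n\le(n+1)(n+2)$, which holds for all integers $n$.

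By \eqref{eq:overlap} we have $\sum_{p'}\alpha_{p'}\chi_l(p')\le\frac12$. So \eqref{eq:corr} gives $\E Z_i^2\le\frac13+\frac16$, and hence $\E\max(Z_i,0)<\frac38$. For two indices with $H_i=H_*$ we use instead $|Z_i|\le\log H_*/\log h$. Thus for some ordering the product in \eqref{eq:order} is $O(H_*h^{3(j-2)/8})$. Finally, $\frac38(j-2)\le\beta_j$ for $j\ge7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cum}]
Split \eqref{eq:red2} into ranges $m_i\sim M_i$ and $\min(h,\|\xi_i\|^{-1})\sim H_i$. It suffices to show that the connected $j$-tuples have total weight $O(H_*h^{\beta_j+\ep})$.

By Lemma \ref{lem:minimal}, we may suppose that the indices are partitioned into $b\ge2$ circuits $S$. Put $H_S=\min_{i\in S}H_i$. A circuit with $|S|\ge3$ has total weight $O(H_Sh^{(|S|-3)/2+\ep})$.

Let $S$ be a circuit of size two in the partition, with entries $\pm\xi$ and denominator $m_S$. By connectedness some other circuit meets $S$, and it contains exactly one element of $S$. So $\xi$ or $-\xi$ is a sum of entries outside $S$. It follows that each prime of $m_S$ divides a denominator outside $S$. It also follows that $H_{S'}\ll H_S$ for some other part $S'$ of the partition.

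Choose the larger circuits first, and then the pairs in a random order. Let $u_S$ be the part of $m_S$ coprime to all earlier denominators. Each prime of $m_S$ divides $u_S$ with probability at most $\frac12$. So some order has $\prod u_S\le\prod m_S^{1/2}$. In dyadic ranges, a pair has $O(h^\ep u_Sm_S/H_S)$ choices, each of weight $\asymp(H_S/m_S)^2$. Together the pairs contribute
\[
\ll h^\ep\prod H_Sm_S^{-1/2}\ll h^\ep\prod H_S^{1/2}.
\]

Now $H_S\ll H_*$ holds either for a larger circuit or for two pairs. Use $H_S\le h$ for the other parts. The total weight is then $\ll H_*h^{(j-b)/2-1+\ep}$. This is acceptable, since $j\ge4$ and $(j-4)/2\le\beta_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $k=2\nu+1$. Summing Theorem \ref{thm:cum} gives $K_j(h)\ll h^{1+\beta_j+\ep}$. In \eqref{eq:cum}, consider a partition $\pi$ with no singletons that does not consist of one triple and $\nu-1$ pairs. Then $\sum_{S\in\pi}(1+\beta_{|S|})\le\nu-\frac1{15}$. The product rule for differences gives, for $1\le J\le h$,
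\[
\Delta_JR_k(h)=\binom k3\mu_{k-3}\,\Delta_J\big(R_3R_2^{\nu-1}\big)(h)+O(h^{\nu-1-1/16}).
\]
Apply the product rule once more. Use \eqref{eq:MS} and \eqref{eq:dlB} for the undifferenced factors, and Theorem \ref{thm:three} for the differenced one. In the ranges (a) and (b), each of the $\nu$ resulting terms is
\[
\tfrac94(\log h)^2(-h\log h)^{\nu-1}\big(1+O((\log\log h)^C/\log h)\big).
\]
This is \eqref{eq:main}. For (b), we add up the exceptional sets over dyadic ranges of $h$. The bounds $\Delta_1R_3\ll\LL^7$ and $\Delta_1R_2\ll\LL$ give the last assertion in the same way. \qed

\section{Function field analogues: Proof of Theorem \ref{thm:ff}}\label{sec:ff}

Over $\F_q[t]$, one denominator and the remaining numerators almost determine a minimal tuple. The reason is that a curve of solutions would have to degenerate at one of its points at infinity. The argument is in the spirit of bend-and-break.

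\begin{proposition}\label{prop:rigid}
Let $j\ge2$ and $D\ge1$. Fix a monic polynomial $m_1$ and nonzero polynomials $a_2,\dots,a_j$ in $\F_q[t]$, all of degree at most $D$. Consider the polynomials $a_1,m_2,\dots,m_j$ of degree at most $D$, with each $m_i$ monic, such that
\[
\frac{a_1}{m_1}+\dots+\frac{a_j}{m_j}=0
\]
and no nonempty proper subsum vanishes. There are at most $(q(jD+1))^{2^j+j}\,j^{jD+1}$ such solutions.
\end{proposition}

\begin{proof}
For $S\subseteq\{1,\dots,j\}$ put $A_S=\sum_{i\in S}a_i\prod_{l\in S\setminus\{i\}}m_l$. Fix the degrees of the $m_i$. For each proper subset $S$ containing $1$, fix also the degree and the leading coefficient of $A_S\neq0$. There are at most $(q(jD+1))^{2^j+j}$ ways to do this.

These conditions and the equation $A_{\{1,\dots,j\}}=0$ define a closed algebraic set $\mathcal Z$ over $\overline{\F}_q$. Its coordinates are the coefficients of $a_1$ and the non-leading coefficients of $m_2,\dots,m_j$. There are at most $jD+1$ coordinates, and the equations have degree at most $j$. Equations of degree at most $j$ in $n$ variables have at most $j^n$ isolated solutions; this is B\'ezout's inequality \cite[Section 12.3]{Ful}, applied to $n$ generic linear combinations of the equations. So it suffices to show that $\mathcal Z$ is finite.

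Suppose that $\mathcal Z$ contains an irreducible curve, with function field $\mathbb K$. Some coordinate is nonconstant on the curve, and so has a pole at some place of $\mathbb K/\overline{\F}_q$. Extend the absolute value at that place to $\mathbb K(t)$ by the Gauss norm, so that the norm $\|\cdot\|$ of a polynomial is the largest absolute value of a coefficient. The generic point of the curve is a solution in $\mathbb K[t]$.

The fixed polynomials $m_1,a_2,\dots,a_j$ have norm $1$, and $\|m_i\|\ge1$ because $m_i$ is monic. The equation then gives $\|a_1\|\le1$. So the pole occurs in some $m_i$, and $S=\{i:\|m_i\|=1\}$ is a proper subset containing $1$. The leading coefficient of $A_S$ is a nonzero constant. Therefore
\[
1\le\|A_S\|=\Big\|\sum_{i\in S}\frac{a_i}{m_i}\Big\|=\Big\|\sum_{i\notin S}\frac{a_i}{m_i}\Big\|<1,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ff}]
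Apply \eqref{eq:red1} with $\ep=1/\log q$, so that $N^\ep=e^h$. Represent each $\xi_i$ by a proper fraction. A sum of proper fractions that vanishes modulo $1$ vanishes exactly. The sum $\sum_{d\in I}e(d\xi_i)$ equals $N$ if $|\xi_i|<1/N$, and equals $0$ otherwise \cite[Section 3]{K}.

Fix $j$, the family of circuits, and the degrees of the $m_i$, which are at most $D=10k^2h$. There are $O(h^k)$ choices. Each tuple that contributes has weight $\prod_iN/|m_i|$. There are $|m_1|$ choices of $m_1$, and at most $|m_i|/N$ choices of each nonzero $a_i$ with $i\ge2$. The number of these choices, multiplied by the weight, is at most $N$.

Now apply Proposition \ref{prop:rigid} to a circuit containing the index $1$. This determines $a_1$ and the denominators in that circuit, in $O(C^h)$ ways, where $C$ depends only on $k$. As long as some denominator is unknown, connectedness provides a circuit containing both a known and an unknown denominator, and we apply the proposition to it. After at most $j$ steps the tuple is determined. Hence $K_k(q^h)\ll e^hh^kC^{kh}N$, as required.
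\end{proof}

\section{Open problems}\label{sec:open}

Our results fall short of two natural statements. The first would unite the two parts of Theorem \ref{thm:main}.

\begin{conjecture}\label{conj:point}
As $h\to\infty$, we have $R_3(h+1)-R_3(h)=(\frac94+o(1))(\log h)^2$.
\end{conjecture}

By Theorem \ref{thm:cum} and \eqref{eq:FG}, this would give the corresponding statement for every odd $k$. The main obstacle comes from triples whose denominators are all below $\exp((\log h)^{2/3})$. A model is the sum of $e(hb/(bx+1))$ over $b$ and $x$ in that range, which arises from the triples $0$, $1/x$, $b/(bx+1)$. Such sums are too short for \eqref{eq:vin}, and we can show that they cancel only on average over $h$.

The second statement is the integer form of Theorem \ref{thm:ff}.

\begin{conjecture}
For all $k\ge2$ and $\ep>0$, we have $K_k(h+1)-K_k(h)\ll_{k,\ep}h^\ep$.
\end{conjecture}

Theorem \ref{thm:cum} proves this for $k\le3$. To follow Section \ref{sec:ff} one would need a version of Proposition \ref{prop:rigid} over $\Z$. For $j=4$, that version already bounds the number of ways of writing a fraction as a sum of three unit fractions by an arbitrarily small power of its denominator. We also do not know how to remove the assumption that $q$ is large from the second assertion of Theorem \ref{thm:ff}.

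\end{document}
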